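\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Overturning and roll-up of periodic vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a periodic vortex sheet of nonnegative strength ceases to be a graph in finite time, unless it has exactly the energy of the flat sheet and converges to it. This holds for every weak solution of the 2D Euler equation with nonnegative vorticity, with no assumption on its size or regularity, and the bound on the time is sharp to leading order. We also show that a sheet which remains a Lipschitz curve conserves its energy and, if this energy is not that of the flat sheet, winds into an unbounded number of layers at an algebraic rate. The proofs rest on an inequality for three point vortices and on two monotonicity formulas.
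\end{abstract}

\maketitle

\section{Introduction}

Consider two horizontal streams of an ideal fluid, with velocity $-1$ above and $+1$ below, separated by a $2\pi$-periodic curve which carries all the vorticity. If the strength of this vortex sheet is positive, it can be parametrized proportionally to circulation as $z(\gamma,t)\in\C$, with $z(\gamma+2\pi,t)=z(\gamma,t)+2\pi$. As long as it is smooth, it obeys the Birkhoff--Rott equation
\begin{equation}\label{BR}
\partial_t\bar z(\gamma,t)=\frac1{2\pi i}\,PV\!\int_{-\pi}^{\pi}\cot\Big(\frac{z(\gamma,t)-z(\gamma',t)}2\Big)\,d\gamma'.
\end{equation}
The flat sheet $z=\gamma$ is a steady solution, and its perturbations of frequency $k$ grow like $e^{|k|t}$ in the linear approximation. This is the Kelvin--Helmholtz instability. In the classical picture of its nonlinear stage, the sheet steepens, overturns and rolls up.

Our aim is to prove that overturning does take place. We show that a sheet can remain a graph for all positive times only if it has the same energy as the flat sheet and converges to it. Every sheet other than the flat one ceases to be a graph in the future or in the past. The theorem covers all weak solutions with nonnegative vorticity, so it stays valid after any singularity that the sheet may form. We then prove that, apart from the same exceptional case, a sheet which remains a Lipschitz curve winds without bound.

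Closed sheets behave differently. G\'omez-Serrano--Park--Shi--Yao proved that bounded stationary sheets of positive strength are unions of concentric circles \cite{GPSY1}, but they also found non-circular closed sheets which rotate forever without changing shape \cite{GPSY2}. Their work raises the question of which vortex sheets can keep a bounded geometry for all time in spite of the instability. Our results answer it in the periodic setting: only those which relax to the flat sheet can. In particular there is no periodic counterpart of the solutions in \cite{GPSY2}, whether steady, travelling or periodic in time.

Global weak solutions with nonnegative vorticity exist by the theorem of Delort \cite{Delort}; see also Majda \cite{Majda} and Schochet \cite{Schochet}. They come from a compactness argument, which says nothing about their shape. Their relation to the Birkhoff--Rott equation was clarified by Lopes Filho--Nussenzveig Lopes--Schochet \cite{LNS} for sheets of square integrable strength, and Shvydkoy \cite{Shvydkoy} proved that sufficiently regular sheets conserve energy. In the present paper the integrability of the strength is a conclusion and not a hypothesis.

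\subsection{Roll-up of the vortex sheet}

Roll-up was first computed by Rosenhead \cite{Rosenhead} with point vortices. Birkhoff--Fisher \cite{BF} questioned his conclusion in a paper entitled \emph{Do vortex sheets roll up?} Moore \cite{Moore} then found by formal asymptotics that the curvature blows up while the slope is still small, in agreement with the computations of Meiron--Baker--Orszag \cite{MBO} and Krasny \cite{Krasny1}. Overturning is therefore expected only after the smooth solution has ceased to exist. It is observed in regularized models \cite{Krasny2}, while for the unregularized problem even the formal description is recent \cite{PS}.

On the rigorous side, Caflisch--Orellana \cite{CO1} proved that small analytic perturbations exist almost up to Moore's time. Duchon--Robert \cite{DR} constructed global graphs which converge to the flat sheet, and singular solutions were obtained by time reversal in \cite{DR,CO2}. Lebeau \cite{Lebeau}, Kamotski--Lebeau \cite{KL} and Wu \cite{Wu} showed that a sheet with mild regularity, and with strength bounded above and below, is analytic. These theorems force a loss of regularity after a singularity, but they do not force the sheet to overturn. We refer to \cite{BL} for a survey. We are not aware of an earlier theorem on the overturning of general vortex sheets, or of small perturbations of the flat one.

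For other interface problems, special turning solutions were constructed by Castro--C\'ordoba--Fefferman--Gancedo--L\'opez-Fern\'andez \cite{CCFGL}, and virial identities were used by Alazard--Zuily \cite{AZ} to prove growth in the Rayleigh--Taylor problem. The winding of particle trajectories near stable Euler flows was studied by Drivas--Elgindi--Jeong \cite{DEJ}.

\subsection{Main strategy}

Up to sign, the Hamiltonian of \eqref{BR} is the real part of a holomorphic functional, the mean of $\log\sin\frac{z-z'}2$ over pairs of particles. By a standard consequence of the Cauchy--Riemann equations, the flow is then the gradient flow of the imaginary part. For a curve, this imaginary part $W$ is a mean angle of the chords. Thus $W$ should increase at a rate equal to the mean square speed of the sheet, and we bound this speed from below in terms of the energy. A second functional $Q$, of the same type as the interaction Morawetz functionals of dispersive equations \cite{CKSTT}, grows exponentially while the sheet is a graph. It gives the sharp time scale.

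The main difficulty is that these computations make no sense for a general weak solution. The vorticity may be concentrated on a Cantor subset of the curve, and the velocity of the sheet need not be defined. A plain regularization of $W$ produces an error as large as the main term. We use instead the kernel $\varphi(|z|)\arctan(y/x)$, where $\varphi(r)$ passes very slowly from $r^2/\ell^2$ to $1$. Its time derivative is an integral over triples of points, and we prove that the integrand is \emph{positive for every triple on a graph} (Lemma \ref{triangle}). For $\varphi=1$ this is Melnikov's formula for the Menger curvature \cite{Melnikov,MV}. The resulting a priori estimate justifies everything else.

We also borrow the formula for the square of a Cauchy transform, which is familiar from the study of reflectionless measures \cite{MPV}, and the method of moments from the confinement literature \cite{ISG,CD}.

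\subsection{Organization of the paper}

Section \ref{sec_eq} contains the definitions and the statements. The results on weak solutions are proved in Section \ref{sec_proof}, and Section \ref{sec_smooth} adds a formula for the rotation of the tangent of a smooth sheet. The inequality for three vortices is proved in Appendix \ref{appendix}.

\section{The equations and the functionals}\label{sec_eq}

We work on the cylinder $\Cyl=\C/2\pi\Z$. We write $z=x+iy$ and $z^\perp=iz$, and $|z|$ is the distance to the origin. For a pair of points $z,z'$ we set $\xi=x-x'$ and $\eta=y-y'$. If the vorticity is $4\pi\mu$, with $\mu$ a probability measure, the velocity is
\[
u=K*\mu,\qquad K(z)=\frac{(-\sinh y,\ \sin x)}{\cosh y-\cos x}.
\]
The kernel $K$ is odd, and $K-2K_0$ is smooth in the closed unit disc, where $K_0(z)=z^\perp/|z|^2$.

A \emph{weak solution} is a weakly continuous family $\mu_t$ of probability measures without atoms such that
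\begin{equation}\label{weak}
\frac d{dt}\int\phi\,d\mu_t=\frac12\iint\big(\nabla\phi(z)-\nabla\phi(z')\big)\cdot K(z-z')\,d\mu_t\,d\mu_t\qquad\text{for all }\phi\in C_c^2(\Cyl).
\end{equation}
This is the vorticity formulation of the Euler equation due to Delort and Schochet \cite{Delort,Schochet}. The absence of atoms is automatic when $u\in L^2_{loc}$, so the class contains all solutions of Delort's type, however they are constructed. A smooth solution of \eqref{BR} corresponds to the image $\mu_t$ of $d\gamma/2\pi$ under $z(\cdot,t)$. We call $\mu$ \emph{flat} if it is the uniform measure on a horizontal circle. Note that \eqref{weak} is invariant under $(t,y)\mapsto(-t,-y)$.

A \emph{moving curve} is the image $\Gamma_t\subset\Cyl$ of a continuous map $c(s,t)\in\C$ which is injective in $s\in\R$ and satisfies $c(s+2\pi,t)=c(s,t)+2\pi$. A weak solution is \emph{carried} by $\Gamma_t$ if $\operatorname{supp}\mu_t\subset\Gamma_t$ for all $t$. We distinguish two kinds of moving curves.
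\begin{itemize}
\item $\Gamma_t$ is a \emph{graph} if $\Gamma_t=\{y=f(x,t)\}$ with $f$ continuous.
\item $\Gamma_t$ is \emph{Lipschitz} if each $(t_0,z_0)$ with $z_0\in\Gamma_{t_0}$ has a neighborhood in which the chords of the curves $\Gamma_t$ avoid a fixed open double cone of directions.
\end{itemize}
The second condition holds when $\partial_sc$ is continuous and nonzero, and it also allows corners. In neither case is anything assumed about the distribution of the vorticity along the curve.

We will use three functionals of a compactly supported $\mu$. The first is the energy
\[
E(\mu)=\iint G(z-z')\,d\mu\,d\mu,\qquad G(z)=-\log\Big|2\sin\frac z2\Big|,
\]
which is normalized to vanish on flat sheets.

For the second, let $\mu$ have no atoms and be supported in a graph. Let $S$ be the $2\pi$-periodic function equal to $x-\pi$ on $(0,2\pi)$, and put
\[
X(x)=\int S(x-x')\,d\mu(z'),\qquad Y=y-\int y'\,d\mu(z').
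\]
Both have zero mean with respect to $\mu$, and $|X|\le\pi$. The function $\gamma=x-X(x)$ is continuous and nondecreasing, and it sends $\mu$ to the uniform measure on $\R/2\pi\Z$. It is the circulation variable, and $X+iY$ is the displacement of the sheet from the flat position. We define
\[
Q(\mu)=-\int XY\,d\mu,\qquad d(\mu)=\int\Big(\sqrt{1+X^2+Y^2}-1\Big)\,d\mu .
\]
Thus $d(\mu)=0$ if and only if $\mu$ is flat.

For the third, let $\Gamma_t$ be a moving curve. For $s<s'$, let $\vartheta_0(t,s,s')$ be the continuous argument of $c(s',t)-c(s,t)$ which vanishes when $s'=s+2\pi$. For $s<s'<s+2\pi$, let $\vartheta(t,s,s')$ be the continuous argument of $\sin\frac12(c(s',t)-c(s,t))$ such that $\vartheta-\vartheta_0\to0$ as $s'\downarrow s$. Let $N(t)\le\infty$ be the \emph{number of layers}, that is, the supremum of the number of points of $\Gamma_t$ on a vertical line.

\begin{lemma}\label{angle}
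The angle $\vartheta$ is a continuous symmetric function $\vartheta(t,z,z')$ of two distinct points of $\Gamma_t$, and $|\vartheta|\le\pi(2N(t)+1)$. For a graph, $|\vartheta|<\pi/2$. For a Lipschitz curve, $\vartheta$ is bounded on compact time intervals.
\end{lemma}

\begin{proof}
By their normalizations, $\vartheta_0$ and $\vartheta$ do not change when $2\pi$ is added to both $s$ and $s'$. The difference $\vartheta(t,s',s+2\pi)-\vartheta(t,s,s')$ is a constant multiple of $2\pi$, and applying this twice shows that it is zero. This proves the symmetry.

We have $\vartheta\in\frac\pi2+\pi\Z$ exactly when $x=x'$. Hence, for fixed $z$, the values of $\vartheta(t,z,\cdot)$ fill an interval of length at most $\pi N(t)$. By symmetry, any two values of $\vartheta(t,\cdot,\cdot)$ differ by at most $2\pi N(t)$. If $c(s,t)$ is a lowest point of the curve, then $\vartheta_0(t,s,\cdot)\in[0,\pi]$, and the first bound follows by letting $s'\downarrow s$.

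For a graph, $\vartheta_0$ and $\vartheta$ never reach $\pm\pi/2$. For a Lipschitz curve, $\vartheta_0$ stays in an interval of length $\pi$ near each point of the diagonal, and we conclude by compactness.
\end{proof}

The \emph{winding} of a solution carried by $\Gamma_t$ is
\[
W(t)=\iint\vartheta(t,z,z')\,d\mu_t\,d\mu_t .
\]
We can now state the Main Theorem.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\mu_t$ be a weak solution on $[0,T)$, $0<T\le\infty$, which is carried by a graph, and assume that $\mu_0$ is not flat.
\begin{itemize}
\item[(a)] If $E(\mu_0)\ne0$ or $Q(\mu_0)\ge0$, then $T<\infty$.
\item[(b)] If $Q(\mu_0)>0$, then $T\le\frac12\log^+\frac1{Q(\mu_0)}+C$.
\item[(c)] If $T=\infty$, then $\mu_t$ converges weakly to a flat sheet, and $\int_t^\infty d(\mu_\tau)\,d\tau\le Ce^{-2t}$ for $t\ge C$.
\end{itemize}
Moreover, the flat sheets are the only weak solutions carried by a graph for all $t\in\R$.
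\end{theorem}

The datum $\gamma+i\varepsilon\sin\gamma$ of \cite{Rosenhead,Moore} and the straight sheets with variable positive strength of \cite{MBO} have $Q=0$, so (a) applies to them at every amplitude. The datum $\gamma+\varepsilon(1-i)\sin\gamma$ of \cite{Krasny1}, $0<\varepsilon\le1$, has $Q=\varepsilon^2/2$. Hence no weak solution issued from it remains a graph beyond the time $\log(1/\varepsilon)+C$. In our units, the analytic solution of \cite{CO1} stays nearly flat up to the time $(1-o(1))\log(1/\varepsilon)$, so the factor $\frac12$ in (b) is optimal. Case (c) does occur, by \cite{DR}.

The next result follows the sheet after it has overturned.

\begin{theorem}\label{winding}
Let $\mu_t$ be a weak solution on $[0,T)$ carried by a moving curve. Assume that the curve is a graph or is Lipschitz. Alternatively, assume that $u\in L^2_tL^\infty_z$ and $\vartheta$ is bounded, both on compact time intervals. Then $E=E(\mu_t)$ is finite and constant, $W$ is nondecreasing, and $N(t)\ge W(t)/2\pi-1/2$. Moreover:
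\begin{itemize}
\item[(a)] If $E>0$, then $W(t)\ge W(0)+cE^2t$, where $c>0$ is an absolute constant.
\item[(b)] If $E<0$, then $W(t)\ge W(0)+c\,t^{2/3}$ for $t\ge1$, where $c>0$ depends only on $\mu_0$.
\item[(c)] If $T=\infty$ and $W$ is bounded, then $E=0$ and $\mu_t$ converges weakly to a flat sheet.
\item[(d)] If $W(t_1)=W(t_2)$ for some $t_1<t_2$, then $\mu_t$ is flat on $[t_1,t_2]$.
\end{itemize}
\end{theorem}

The winding counts the turns of a spiral as well as the folds which wrap around the cylinder. For smooth sheets of positive energy we can show that there are genuine turns. Let $\arg\partial_\gamma z$ be the limit of $\vartheta_0$ on the diagonal. It vanishes at a lowest point of the sheet.

\begin{theorem}\label{smooth}
Let $z$ be a smooth solution of \eqref{BR} on $[0,T)$, with $z(\cdot,t)$ injective and $\partial_\gamma z\ne0$. Then the mean tangent angle $\Theta(t)=\frac1{2\pi}\int_{-\pi}^\pi\arg\partial_\gamma z\,d\gamma$ is nondecreasing, and $\Theta(t)\ge\Theta(0)+Et/\pi^2$.
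\end{theorem}

We do not claim that a weak solution remains a curve. In Theorem \ref{main} the graph property may be lost through a fold, a spiral, or a thickening of the sheet, and we do not decide among these.

\section{Proof of the Main Theorem}\label{sec_proof}

We first express the evolution of a quadratic functional as an integral over triples of points. We then prove the a priori estimate, which provides a square integrable velocity for the sheet. With this velocity we compute the evolution of $E$ and $W$ and obtain Theorem \ref{winding}. Finally we study $Q$ and prove Theorem \ref{main}.

Throughout, $\mu_t$ is a weak solution carried by a moving curve and $[t_1,t_2]$ is a compact time interval. The supports are uniformly bounded on $[t_1,t_2]$, so \eqref{weak} holds for all $\phi\in C^2$. Taking $\phi=y$ shows that the mean height is constant, and we assume that it is zero. Since $|K_2(z)|\le1/|\sinh y|$, we also have
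\begin{equation}\label{moment}
\Big|\frac d{dt}\int g(y)\,d\mu_t\Big|\le\frac12\iint_{\eta\neq0}\frac{|g'(y)-g'(y')|}{|\sinh\eta|}\,d\mu_t\,d\mu_t .
\end{equation}
We set $\chi_\ell(z)=\chi(|z|/\ell)$, where $\chi$ is smooth and nondecreasing, vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. We denote by $\rho_\ell$ a nonnegative radial mollifier supported in $B(0,\ell)$.

\subsection{Evolution of quadratic functionals}

Consider the compact set
\[
\cP=\{(t,z,z'):\ t\in[t_1,t_2],\ z,z'\in\Gamma_t\}
\]
and the measure $d\m=d\mu_t(z_1)\,d\mu_t(z_2)\,d\mu_t(z_3)\,dt$, $t\in[t_1,t_2]$. Since there are no atoms, $\m$-almost every triple consists of distinct points. We write $z_{ij}=z_i-z_j$ and $L=\max|z_{ij}|$. For a kernel $k(t,z,z')$ which is symmetric in $z,z'$, let
\begin{equation}\label{defT}
\cT_k=\sum_{l=1}^3\big(\nabla_1k(z_i,z_l)-\nabla_1k(z_j,z_l)\big)\cdot K(z_{ij}),\qquad\{i,j,l\}=\{1,2,3\},
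\end{equation}
where $\nabla_1$ is the gradient in the first point.

\begin{lemma}\label{pair}
If $k$ is symmetric and smooth in a neighborhood of $\cP$, then
\[
\iint k\,d\mu_t\,d\mu_t\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\iint\partial_tk\,d\mu_t\,d\mu_t\,dt+\frac13\int\cT_k\,d\m .
\]
\end{lemma}

\begin{proof}
After multiplying by a symmetric cutoff equal to $1$ near $\cP$, we may assume that $k$ is smooth everywhere with compact support. For $k=a(t)\phi(z)\phi(z')$ the formula follows from \eqref{weak} and the product rule. Such kernels span a $C^2$-dense subspace of the symmetric ones. Both sides are continuous in $C^2$ because $|K(z)|\lesssim1+1/|z|$.
\end{proof}

\subsection{The a priori estimate}

Define the truncated velocity and the density at scale $\ell$ by
\[
u^\ell=(\chi_\ell K)*\mu_t,\qquad n_\ell(t,z)=\frac{\mu_t(B(z,\ell))}\ell .
\]
We say that the solution has \emph{finite action} if, on every compact time interval,
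\begin{equation}\label{action}
\sup_{0<\ell\le1}\int_{t_1}^{t_2}\!\!\int\big(|u^\ell|^2+n_\ell^2\big)\,d\mu_t\,dt<\infty .
\end{equation}
This holds when $u\in L^2_tL^\infty_z$. Indeed, $n_\ell\lesssim\|u\|_\infty$ because $\operatorname{curl}u=4\pi\mu$, and $|u^\ell-\rho_\ell*u|\lesssim n_\ell$ because $K$ is harmonic away from the origin. Our goal is to obtain \eqref{action} with no assumption on $u$. Let
\[
\theta(z)=\arctan\frac yx,\qquad\varphi(r)=\varphi_\ell(r)=\big(1+(\ell/r)^\delta\big)^{-2/\delta},\qquad\delta=10^{-3}.
\]
The function $\varphi$ is increasing, $\varphi(r)\le\min(1,r^2/\ell^2)$, and $r|\varphi'|+r^2|\varphi''|\lesssim\varphi$. As $\ell\to0$, we have $\varphi\to1$ and $\varphi'\to0$ pointwise. The following inequality is proved in Appendix \ref{appendix}.

\begin{lemma}\label{triangle}
Let $k_0(z)=\varphi(|z|)\theta(z)$. If $z_1,z_2,z_3\in\R^2$ have distinct abscissae, then
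\[
\cT^0:=\sum_{l=1}^3\big(\nabla k_0(z_{il})-\nabla k_0(z_{jl})\big)\cdot K_0(z_{ij})\ \ge\ \frac{\varphi'(L)}{200\,L}.
\]
\end{lemma}

In particular $\cT^0\ge0$, and $\cT^0\ge c\,\ell^{-2}$ when $L\le\ell$. Since $\nabla\theta=K_0$, Melnikov's identity \cite{Melnikov} gives
\begin{equation}\label{menger}
\lim_{\ell\to0}\cT^0=2\sum_{l=1}^3K_0(z_{li})\cdot K_0(z_{lj})=\frac1{R^2},
\end{equation}
where $R\le\infty$ is the radius of the circle through the three points.

\begin{proposition}\label{apriori}
A weak solution carried by a graph or by a Lipschitz curve has finite action.
\end{proposition}

\begin{proof}
In this proof the constants may depend on the moving curve and on $[t_1,t_2]$. They do not depend on $\ell$ unless this is indicated.

\emph{Step 1: the kernel.} In the Lipschitz case, compactness provides $r_0\in(0,\frac12]$, finitely many smooth functions $\zeta_p(t,z)\ge0$ whose sum is $1$ on the moving curve, and smooth, even, $0$-homogeneous functions $\theta_p$ on $\R^2\setminus\{0\}$ with the following property. If $z\in\Gamma_t$ and $\zeta_p(t,z)\ne0$, then near every chord of $\Gamma_t\cap\overline B(z,r_0)$ the function $\theta_p$ agrees with a fixed rotated copy of $\theta$. It is obtained by smoothing the jump of that copy inside the cone avoided by the chords. In the case of a graph we use a single index, with $\zeta_1=1$, $\theta_1=\theta$ and $r_0=\frac12$. In both cases we set
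\[
k(t,z,z')=\sum_p\frac{\zeta_p(t,z)+\zeta_p(t,z')}2\,\big((1-\chi_{2r_0})\,\varphi(|\cdot|)\,\theta_p\big)(z-z').
\]
On $\cP$, with $r=|z-z'|$, we have
\begin{equation}\label{kbounds}
|k|+|\partial_tk|+r|\nabla_1k|+|\nabla_1k(z,z')+\nabla_1k(z',z)|\lesssim\varphi(r)\le1.
\end{equation}
We claim that for distinct points of $\Gamma_t$,
\begin{equation}\label{approx}
\Big|\cT_k-2\cdot\mathbf 1_{L\le r_0}\sum_p\zeta_p(t,z_1)\,\cT^0_p\Big|\lesssim1+\frac1{L+\ell},
\end{equation}
where $\cT^0_p$ is the quantity of Lemma \ref{triangle} in the $p$-th rotated frame.

Let $z_iz_j$ be the shortest side, so that the other two have length at least $L/2$. We group the terms of \eqref{defT} as
\begin{equation}\label{group}
\begin{split}
\cT_k={}&\big(\nabla_1k(z_i,z_l)-\nabla_1k(z_j,z_l)\big)\cdot K(z_{ij})+\nabla_1k(z_l,z_i)\cdot K(z_{lj})+\nabla_1k(z_l,z_j)\cdot K(z_{li})\\
&+\nabla_1k(z_i,z_j)\cdot\big(K(z_{il})-K(z_{jl})\big)+\big(\nabla_1k(z_i,z_j)+\nabla_1k(z_j,z_i)\big)\cdot K(z_{jl}).
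\end{split}
\end{equation}
Suppose that $L>r_0$. The kernel $k$ is smooth, uniformly in $\ell$, near the compact set $\cP\cap\{r\ge r_0/2\}$; for a graph this holds because that set does not meet $\{x=x'\}$. So the first line of \eqref{group} is bounded. The second line is bounded by \eqref{kbounds}.

Suppose that $L\le r_0$, and lift the triple to the plane. Since $K-2K_0$ is Lipschitz, replacing $K$ by $2K_0$ changes $\cT_k$ by $O(1)$. This is seen by writing the contribution of each of the three sides as in the second line of \eqref{group}. In the case of a graph, \eqref{approx} follows.

In the Lipschitz case it remains to estimate the contribution of $\tilde k=k-\sum_p\zeta_p(t,z_1)\varphi\theta_p$, with $z_1$ frozen in the coefficients. We work in $B(z_1,2L)$, where the coefficients of $\tilde k$ are $O(L)$. On the shortest side, of length $r$, we have $|\nabla_1\tilde k|\lesssim L\varphi(r)/r$, and the symmetric sum in \eqref{group} is $O(\varphi(r))$. On pairs at distance comparable to $L$, we have $|\nabla_1\tilde k|\lesssim\varphi(L)$ and $|\nabla_1^2\tilde k|\lesssim\varphi(L)/L$. Hence each term of \eqref{group} is $O(\varphi(L)/L)$. As $\varphi(L)/L\lesssim1/(L+\ell)$, the claim is proved.

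\emph{Step 2: an upper bound.} We show that
\begin{equation}\label{upper}
\int\cT_k\,d\m\le C.
\end{equation}
For $\epsilon<r_0/4$, the kernel $k^\epsilon=\chi_\epsilon(z-z')k$ is smooth near $\cP$. Lemma \ref{pair} gives $\int\cT_{k^\epsilon}\,d\m\le C$, and $\cT_{k^\epsilon}\to\cT_k$ almost everywhere. By Fatou's lemma, it suffices to check that $\cT_{k^\epsilon}\ge-C_\ell$ uniformly in $\epsilon$. For $L>r_0$ this follows as in Step 1. In the Lipschitz case it holds because $k^\epsilon$ is bounded in $C^{1,1}$ by $C_\ell$.

For a graph and $L\le r_0$, put $\varphi^\epsilon=\chi_\epsilon\varphi$. The derivatives of the field $V=\nabla(\varphi^\epsilon\theta)$ are bounded by $C_\ell$ away from the vertical axis. When the axis is crossed from left to right, $V_1$ is continuous and $V_2$ jumps by $\pi(\varphi^\epsilon)'(|y|)\ge0$. Since $K_2(z_{ij})$ has the sign of $x_i-x_j$, the jump makes a nonnegative contribution to $(V(z_{il})-V(z_{jl}))\cdot K(z_{ij})$. This proves \eqref{upper}.

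\emph{Step 3: density and curvature.} Let $a_n=4^n\,\m\{L\le2^{-n}\}$. Taking $\ell=2^{-n}\le r_0$ in \eqref{approx}, \eqref{upper} and Lemma \ref{triangle}, we find
\[
a_n\le C+C\int\frac{d\m}{L+2^{-n}}\le C+C\sum_{j=0}^n2^{-j}a_j .
\]
Each $a_j$ is finite, and $C\sum_{j>j_0}2^{-j}\le\frac12$ for $j_0$ large, so $\sup_na_n<\infty$. This bounds the term $n_\ell^2$ in \eqref{action}, and it shows that $1/L$ is integrable with respect to $\m$. We return to \eqref{approx} and \eqref{upper} and let $\ell\to0$. By \eqref{menger} and Fatou's lemma,
\[
\int_{L\le r_0}R^{-2}\,d\m<\infty .
\]

\emph{Step 4: the velocity.} Here we follow \cite{MV}. With $K^\ell=\chi_\ell K$, the space-time integral of $|u^\ell|^2$ equals $\frac13\int\mathcal S\,d\m$, where
\[
\mathcal S=K^\ell(z_{ij})\cdot\big(K^\ell(z_{il})-K^\ell(z_{jl})\big)+K^\ell(z_{il})\cdot K^\ell(z_{jl})
\]
is symmetric in the three points. Taking $z_iz_j$ to be the shortest side, we see that $|\mathcal S|\lesssim1+(L+\ell)^{-2}$. If $L\le r_0$ and all the sides are at least $\ell$, then $\mathcal S=2R^{-2}+O(1)$. The triples with a side shorter than $\ell$ contribute at most
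\[
C+C\int\frac{\mathbf 1_{|z_{12}|<\ell}}{(|z_{13}|+\ell)^2}\,d\m\le C+C\sum_{j\ge0,\ 2^j\ell\le1}2^{-j}\int_{t_1}^{t_2}\!\!\int n_\ell\,n_{2^j\ell}\,d\mu_t\,dt\le C .
\]
Together with Step 3, this proves \eqref{action}.
\end{proof}

\subsection{Energy and winding}

From now on the solution has finite action. Let $U$ be a weak limit point of $u^\ell$ in $L^2(d\mu_t\,dt)$ as $\ell\to0$. Since $\chi_\ell K$ is odd and there are no atoms, symmetrization and dominated convergence show that, for almost every $t$,
\begin{equation}\label{defU}
\int f\cdot U\,d\mu_t=\frac12\iint\big(f(z)-f(z')\big)\cdot K(z-z')\,d\mu_t\,d\mu_t\qquad\text{for all }f\in C^1(\Cyl;\R^2).
\end{equation}
This determines $U$, so the whole family converges. The field $U$ is the velocity of the sheet, and we put
\[
A(t)=\int|U|^2\,d\mu_t .
\]
When $\partial_tk=0$, Lemma \ref{pair} becomes
\begin{equation}\label{pairU}
\iint k\,d\mu_t\,d\mu_t\,\Big|_{t_1}^{t_2}=2\int_{t_1}^{t_2}\!\!\iint\nabla_1k(t,z,z')\cdot U(t,z)\,d\mu_t\,d\mu_t\,dt .
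\end{equation}

\begin{proposition}\label{EW}
The energy is finite and constant. If $\vartheta$ is bounded on $[t_1,t_2]$, then
\[
W(t_2)-W(t_1)=\int_{t_1}^{t_2}A(t)\,dt .
\]
\end{proposition}

\begin{proof}
Suppose that $b_\ell(t,z,z')$ is antisymmetric in $z,z'$ and that $|b_\ell|\lesssim\ell^{-1}\mathbf 1_{|z-z'|<\ell}$. Then
\begin{equation}\label{null}
\int b_\ell(t,z,z')\,d\mu_t(z')\rightharpoonup0\quad\text{in }L^2(d\mu_t\,dt)\text{ as }\ell\to0 .
\end{equation}
Indeed, these functions are bounded by $Cn_\ell$. After symmetrization, their pairing with a Lipschitz function is controlled by the measure of the set of pairs with $|z-z'|<\ell$, which tends to zero.

The function $\vartheta$ is a continuous branch of $\arg\sin\frac12(z-z')$ modulo $\pi$. Hence $k=\chi_\ell(z-z')\vartheta$ extends smoothly to a neighborhood of $\cP$, with $\partial_tk=0$ and
\[
2\nabla_1k=\chi_\ell K+2\vartheta\nabla\chi_\ell .
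\]
The last term is of the type considered in \eqref{null}. Letting $\ell\to0$ in \eqref{pairU} gives the formula for $W$.

For the energy we take $k=(\rho_\ell*G)(z-z')$. Then $2\nabla_1k=(\rho_\ell*K)^\perp$, and \eqref{null} applies to $\rho_\ell*K-\chi_\ell K$. So the right side of \eqref{pairU} tends to the integral of $U^\perp\cdot U=0$. Since $G$ is superharmonic, $\iint k\,d\mu_t\,d\mu_t$ increases to $E(\mu_t)$ for every $t$. The bound on $n_\ell$ shows that $E(\mu_t)$ is finite for almost every $t$. It is therefore finite and constant.
\end{proof}

\subsection{A lower bound for the speed of the sheet}

For a compactly supported $\mu$ of mean height zero, define
\[
P(\mu)=\frac12\iint\frac{\eta\sinh\eta}{\cosh\eta-\cos\xi}\,d\mu\,d\mu .
\]
The integrand is at least $\eta\tanh(\eta/2)\gtrsim\sqrt{1+\eta^2}-1$. By Jensen's inequality,
\begin{equation}\label{Plower}
P\gtrsim\int\big(\sqrt{1+y^2}-1\big)\,d\mu .
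\end{equation}

\begin{lemma}\label{coercive}
For every $t$ we have
\begin{equation}\label{EP}
E+P=\frac1{4\pi}\int_\Cyl u_2^2\,dx\,dy .
\end{equation}
For almost every $t$, with an absolute constant $C$,
\begin{equation}\label{EPbound}
P=-\int yU_1\,d\mu_t\qquad\text{and}\qquad E+P\le C\int|U|\,d\mu_t .
\end{equation}
\end{lemma}

\begin{proof}
We have $K_2(z)=2\sum_{k\ge1}e^{-k|y|}\sin kx$ and $G(z)=-\frac{|y|}2+\sum_{k\ge1}k^{-1}e^{-k|y|}\cos kx$. Therefore
\[
\frac1{4\pi}\int_\Cyl K_2(\cdot-z)K_2(\cdot-z')=\sum_{k\ge1}\Big(\frac1k+|\eta|\Big)e^{-k|\eta|}\cos k\xi=G(z-z')+\frac{\eta\sinh\eta}{2(\cosh\eta-\cos\xi)}
\]
for $\eta\ne0$, and the two extreme members agree for all $z\ne z'$ by continuity. Integration gives \eqref{EP}. Here and below, Fubini's theorem applies because the energy is finite. The formula for $P$ is \eqref{defU} with $f=(y,0)$.

Let $\cK(z)=K_1-iK_2=-i\cot(z/2)$, and put $w=u_1-iu_2=\cK*\mu_t$ and $\bar U=U_1-iU_2$. The addition formula for the cotangent reads
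\[
\cK(z-z_1)\cK(z-z_2)=1+\cK(z_{12})\big(\cK(z-z_1)-\cK(z-z_2)\big).
\]
We integrate it against a test function in $z$, then against $d\mu_t(z_1)\,d\mu_t(z_2)$, and use \eqref{defU}. The result is
\[
w^2=1+2\,\cK*(\bar U\mu_t)\qquad\text{almost everywhere}.
\]
Denote by $\langle\cdot\rangle$ the average in $x$, and let $g(y)=\langle w^2\rangle$ and $m=\int|U|\,d\mu_t$. We have $\langle\cK\rangle=-\operatorname{sgn}y$, and $\tilde\cK=\cK-\langle\cK\rangle$ is integrable on $\Cyl$. Hence
\begin{equation}\label{w2}
\int_\Cyl|w^2-g|\le Cm,\qquad|g-1|\le2m .
\end{equation}

Next, $g=\langle w\rangle^2+h$, where $\langle w\rangle$ is real and $h=\langle(\tilde\cK*\mu_t)^2\rangle$. The kernel $\tilde\cK$ equals $-2\sum_{k\ge1}e^{ikz}$ for $y>0$ and $2\sum_{k\ge1}e^{-ikz}$ for $y<0$. So the average of $\tilde\cK(z-z_1)\tilde\cK(z-z_2)$ vanishes unless $y$ lies between $y_1$ and $y_2$, and in that case its modulus is at most $4/(e^{|y_1-y_2|}-1)$. It follows that $\int|h|\,dy\le4$.

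We always have $|g|-\Re g\le2|h|$. If $m\le\frac14$, then $\Re g\ge\frac12$ and $|g|-\Re g\le(\Im g)^2\le2m|h|$. Thus $|g|-\Re g\le8m|h|$ in all cases. Since $2u_2^2=|w^2|-\Re w^2$, this and \eqref{w2} give $\int_\Cyl u_2^2\le Cm$.
\end{proof}

\subsection{Proof of Theorem \ref{winding}}

Under each of the hypotheses, the solution has finite action and $\vartheta$ is bounded on compact time intervals. The first assertions follow from Proposition \ref{EW} and Lemma \ref{angle}, and it remains to estimate $A$ from below.

(a) Since $P\ge0$, \eqref{EPbound} gives $A\ge cE^2$.

(b) Let $M_p=\int|y|^p\,d\mu_t$, and allow the constants to depend on $\mu_0$. By \eqref{Plower}--\eqref{EPbound}, for almost every time,
\[
E^2\le P^2\le M_2A,\qquad M_1\lesssim1+P\lesssim1+A^{1/2}.
\]
Using $y^3-y'^3=\eta(\eta^2+3yy')$ in \eqref{moment}, we get $M_4'\lesssim1+M_1^2\lesssim1+A$. Fix $t\ge1$. If $\int_0^tA\ge t$, there is nothing to prove. Otherwise $M_4\lesssim t$ on $[0,t]$. At almost every time in $[0,t]$ at which $A\le1$, we then have
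\[
M_2\le M_1^{2/3}M_4^{1/3}\lesssim t^{1/3}.
\]
Hence $A\gtrsim t^{-1/3}$ almost everywhere on $[0,t]$, which proves (b).

(c) By (a) and (b) we have $E=0$, and $\int_0^\infty A<\infty$. Given $t_n\to\infty$, choose $\tau_n\in[t_n,t_n+1]$ at which \eqref{EPbound} holds and such that $A(\tau_n)\to0$. At these times $P\to0$ and $u_2\to0$ in $L^2(\Cyl)$. By \eqref{Plower}, the measures $\mu_{\tau_n}$ concentrate on $\{y=0\}$. Since $4\pi\partial_x\mu=\Delta u_2$, they converge to the flat sheet. So does $\mu_{t_n}$, because $|\frac d{dt}\int\phi\,d\mu_t|\le\|\nabla\phi\|_\infty A^{1/2}$.

(d) For almost every $t\in[t_1,t_2]$ we have $U=0$. Then $P=0$ and $u_2=0$, so $\mu_t$ is flat. Weak continuity gives the same for every $t\in[t_1,t_2]$. \qed

\subsection{Growth of $Q$}

In this subsection the solution is carried by a graph, and all constants are absolute. We view $\sigma=X+iY$ as a bounded periodic function of the uniformly distributed variable $\gamma=x-X$. For a pair of points we choose the lifts so that $\xi\in(0,2\pi)$. Then $\alpha=\gamma-\gamma'$ lies in $(0,2\pi)$ for almost every pair, and $X-X'=\xi-\alpha$. With $\xi_n=\xi+2\pi n$ and $\alpha_n=\alpha+2\pi n$, define
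\begin{equation}\label{defD}
D(\mu)=\iint\sum_{n\in\Z}\frac{\xi_n}{\alpha_n}\,\frac{(X-X')^2+\eta^2}{\xi_n^2+\eta^2}\,d\mu\,d\mu .
\end{equation}
Every term is nonnegative, because $\xi_n$ and $\alpha_n$ have the same sign.

\begin{proposition}\label{Qmono}
The function $Q(t)=Q(\mu_t)$ is locally absolutely continuous, and $Q'\ge D(\mu_t)$ almost everywhere.
\end{proposition}

\begin{proof}
We have $Q=-\frac12\iint\eta S(\xi)\,d\mu_t\,d\mu_t$. The kernels $-\frac12\eta S(\xi)\chi_\ell(z-z')$ are smooth near $\cP$, and their gradients are bounded on $\cP$ uniformly in $\ell$. By Proposition \ref{apriori} we may use \eqref{pairU}, and in the limit $\ell\to0$ we obtain
\[
Q'=-\int(YU_1+XU_2)\,d\mu_t .
\]
Let $X^\epsilon$ be a mollification of $X$ in $x$. It converges uniformly to $X$, and $(X^\epsilon)'\le1$. For this reason, the integrand on the right of \eqref{defU} with $f=-(Y,X^\epsilon)$ is bounded below uniformly in $\epsilon$. By Fatou's lemma,
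\[
Q'\ge\iint F\,d\mu_t\,d\mu_t,\qquad F=\frac{\eta\sinh\eta-(\xi-\alpha)\sin\xi}{2(\cosh\eta-\cos\xi)}\ge-C .
\]
The partial fraction expansion of the cotangent gives
\[
F+\frac{\xi-\alpha}2\cot\frac\alpha2=\sum_n\Big[\frac{\eta^2-(\xi-\alpha)\xi_n}{\xi_n^2+\eta^2}+\frac{\xi-\alpha}{\alpha_n}\Big]=\sum_n\frac{\xi_n}{\alpha_n}\,\frac{(\xi-\alpha)^2+\eta^2}{\xi_n^2+\eta^2}.
\]
For each fixed $\alpha$, the function $\xi-\alpha=X(\gamma'+\alpha)-X(\gamma')$ has zero mean in $\gamma'$. So the term added to $F$ has zero integral over $\{\epsilon<\alpha<2\pi-\epsilon\}$. Letting $\epsilon\to0$ shows that $\iint F\,d\mu_t\,d\mu_t=D$.
\end{proof}

\begin{lemma}\label{Dlower}
We have $D\gtrsim d\gtrsim|Q|$. If $D$ is sufficiently small, then $2|Q|\le(1+CD^{1/12})D$.
\end{lemma}

\begin{proof}
If $|\xi_n|\ge\pi$, then $\xi_n/\alpha_n\ge\frac13$. Keeping only these terms, we see that the integrand in \eqref{defD} is at least
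\[
c\,\frac{|\sigma-\sigma'|^2}{1+|\eta|}\gtrsim\sqrt{1+|\sigma-\sigma'|^2}-1 .
\]
Jensen's inequality gives $D\gtrsim d$. The bound $|Q|\lesssim d$ follows from $|X|\le\pi$.

Now assume that $\lambda=D^{1/12}$ is positive and small. Since $\gamma+X$ is nondecreasing in $\gamma$, we have $\|X\|_\infty^3\lesssim\int X^2\,d\mu\lesssim D$, that is, $|X|\lesssim\lambda^4$. Let $\tilde Y$ be the truncation of $Y$ at the levels $\pm\lambda^2$. Put $\tilde\sigma=X+i\tilde Y$, and let $c_k$ be its Fourier coefficients in $\gamma$. As $X$ has zero mean,
\begin{equation}\label{Qtrunc}
2|Q|\le\sum_{k\ne0}|c_k|^2+C\lambda^4\int_{|Y|>\lambda^2}|Y|\,d\mu\le\sum_{k\ne0}|c_k|^2+C\lambda^2D .
\end{equation}

We restrict \eqref{defD} to $\lambda<\alpha<2\pi-\lambda$. There $\xi_n=\alpha_n(1+O(\lambda^3))$ and $|X-X'|\le|\xi_n|$. Each term is then nondecreasing in $|\eta|$, so we may replace $\eta$ by $\tilde Y-\tilde Y'=O(\lambda^2)$. Using $\sum_n\alpha_n^{-2}=(4\sin^2\frac\alpha2)^{-1}$ and Parseval's identity, we find
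\[
D\ge(1-C\lambda)\sum_{k\ne0}m_{|k|}|c_k|^2,\qquad m_k=\frac1{2\pi}\int_\lambda^{2\pi-\lambda}\frac{\sin^2(k\alpha/2)}{\sin^2(\alpha/2)}\,d\alpha .
\]
If $1\le k\le1/\lambda$, then $m_k\ge k-k^2\lambda/\pi\ge1-\lambda$. If $k>1/\lambda$, the interval $[\lambda,8\lambda]$ contains a period of the numerator and contributes at least $c/\lambda\ge1$. Together with \eqref{Qtrunc}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We start with (b). By Proposition \ref{Qmono} and Lemma \ref{Dlower}, there is an absolute constant $q_0\in(0,1)$ such that
\[
Q'\ge\frac{2Q}{1+CQ^{1/12}}\qquad\text{at almost every time at which }0<Q\le q_0 .
\]
Indeed, either $D\ge2Q$, or $D$ is small and the second part of the lemma applies. If the solution lasts long enough, it therefore satisfies $Q(t_*)\ge q_0$ at some time $t_*\le\frac12\log^+(1/Q(0))+C$.

It remains to bound $T-t_*$. Let $H(t)=\int\sqrt{1+y^2}\,d\mu_t\ge1$. Then $Q\le\pi H$ and $Q'\ge c(H-1)$, and $|H'|\le\frac12$ by \eqref{moment}. Hence
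\[
Q(t_*+1)\ge\max\big\{q_0,\ c\big(H(t_*)-\tfrac32\big)\big\}\ge c'H(t_*).
\]
Since also $Q'\ge cQ$, for $0\le\tau<T-t_*-1$ we obtain
\[
c'H(t_*)e^{c\tau}\le Q(t_*+1+\tau)\le\pi(2+\tau)H(t_*).
\]
So $\tau$ is bounded by an absolute constant, and (b) follows.

Assume now that $T=\infty$. Since $|W|\le\pi/2$, Theorem \ref{winding}(c) shows that $E=0$ and that $\mu_t$ converges to a flat sheet. Applying (b) from each initial time gives $Q(t)\le0$ for all $t$. Therefore
\begin{equation}\label{tail}
\int_t^\infty d(\mu_\tau)\,d\tau\lesssim\int_t^\infty Q'\,d\tau\le|Q(t)| .
\end{equation}
If $Q(0)$ were zero, $\mu_t$ would be flat for almost every $t$, and by continuity for $t=0$. This proves (a).

For (c), fix $t$ and apply (b) to the solution obtained from $\mu_{t-\tau}$, $0\le\tau<t$, by the reflection $y\mapsto-y$. Its initial value of $Q$ is $|Q(t)|$. Unless this number is zero, we get $t\le\frac12\log^+(1/|Q(t)|)+C$. Thus $|Q(t)|\le e^{2C-2t}$ for $t>C$, and (c) follows from \eqref{tail}.

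Finally, suppose that a solution is carried by a graph for all $t\in\R$ and is not flat at some time. Then either this solution or its time reversal has $Q\ge0$ at that time, which contradicts (a). \qed

\section{Smooth sheets}\label{sec_smooth}

\begin{proof}[Proof of Theorem \ref{smooth}]
The function $w=u_1-iu_2$ is holomorphic in the regions $\Omega_+$ above and $\Omega_-$ below the sheet. It is smooth up to the boundary and tends to $\mp1$ exponentially as $y\to\pm\infty$. By the Plemelj formulas, its boundary values satisfy
\[
w_++w_-=2\,\partial_t\bar z,\qquad w_--w_+=\frac2{\partial_\gamma z}.
\]
Hence
\[
\Theta'=-\frac1{2\pi}\Im\int_{-\pi}^\pi\frac{\partial_\gamma\partial_t\bar z}{\partial_\gamma\bar z}\,d\gamma=-\frac1{8\pi}\Im\oint(\bar w_--\bar w_+)\,d(w_++w_-).
\]
After an integration by parts, the two mixed terms add up to $2\Re\oint\bar w_-\,dw_+$, which is real. By Green's formula, $\oint\bar w_\pm\,dw_\pm=\pm2i\int_{\Omega_\pm}|w'|^2$. We obtain
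\begin{equation}\label{Theta}
\Theta'=\frac1{4\pi}\int_{\Omega_+\cup\,\Omega_-}|w'|^2\,dx\,dy\ \ge0 .
\end{equation}

By Sard's theorem, almost every horizontal circle meets the sheet transversally, if at all. When it crosses the sheet from left to right, $u_2$ jumps by $2|\Im\partial_\gamma z|/|\partial_\gamma z|^2>0$. So $u_2$ can decrease only between the crossings, and by periodicity its oscillation on the circle is at most $\int|w'|\,dx$. Since $u_2$ has zero mean in $x$,
\[
\int u_2^2\,dx\le\frac\pi2\Big(\int|w'|\,dx\Big)^2\le\pi^2\int|w'|^2\,dx .
\]
Integrating in $y$ and using \eqref{Theta} and \eqref{EP}, we conclude that $\Theta'\ge(E+P)/\pi^2\ge E/\pi^2$.
\end{proof}

\appendix
\section{An inequality for three vortices}\label{appendix}

\subsection{Elementary inequalities}

Consider a triangle, possibly degenerate, whose longest side has length $1$. Let $b,c\in(0,1]$ be the other sides, so that $b+c\ge1$. Let $B,C\in[0,\frac\pi2)$ be the angles opposite to them, and let $h$ be twice the area.

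\begin{lemma}\label{A1}
We have $h\big[B(b^{-2}-1)+C(c^{-2}-1)\big]\le1$.
\end{lemma}

\begin{proof}
We may assume that $h>0$, and we replace $B$ and $C$ by the larger numbers $\tan B$ and $\tan C$. Since $b=\sin B/\sin(B+C)$ and $h=b\sin C$,
\[
h\,(b^{-2}-1)\tan B=\sin^2C\,\big(1+\cot(B+C)\tan B\big).
\]
We add the symmetric expression and use the identities
\begin{gather*}
\sin^2B+\sin^2C=1-\cos(B+C)\cos(B-C),\\
\sin^2C\tan B+\sin^2B\tan C=\tan B\tan C\sin(B+C)\cos(B-C).
\end{gather*}
The sum equals $1-\cos^2(B+C)\cos(B-C)/(\cos B\cos C)$, which is at most $1$.
\end{proof}

For $\beta\in[0,2]$, define
\[
m(\beta)=\frac{b^{2-\beta}-b^2}c+\frac{c^{2-\beta}-c^2}b,\qquad
\bar m(\beta)=\begin{cases}\beta,&\beta\le1,\\ \beta(1+\beta)/2,&\beta\ge1.\end{cases}
\]

\begin{lemma}\label{A2}
We have $m(\beta)\le\bar m(\beta)$.
\end{lemma}

\begin{proof}
Let $s=b+c\ge1$. Then
\[
bc\,m(1)=b^2+c^2-s(b^2-bc+c^2)\le bc,\qquad bc\,(m(2)-3)=(s-1)\big(3bc-s(s+1)\big)\le0 .
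\]
So $m(\beta)/\beta$ is at most $1$ at $\beta=1$ and at most $\frac32$ at $\beta=2$. This function is nondecreasing and convex, because $(b^{-\beta}-1)/\beta=\int_0^{\log(1/b)}e^{\beta\tau}\,d\tau$. The lemma follows.
\end{proof}

\begin{lemma}\label{A3}
Let $\alpha=2-\beta$ and $\kappa=\sqrt{1+\pi^2\alpha^2/4}$. Then
\[
3-\alpha-\kappa\,\bar m(\beta)\ge\frac\alpha{110},\qquad3-\bar m(\beta)\le\frac52\alpha .
\]
\end{lemma}

\begin{proof}
Both $\alpha^2\beta$ and $\alpha\beta^2$ are at most $32/27$. Put $\nu=3-8\pi^2/27$, so that $0.075<\nu<1$.

If $\beta\le1$, then $(\kappa\beta)^2\le\beta^2+(3-\nu)\beta\le(1+\beta)^2-\nu$. Hence
\[
3-\alpha-\kappa\bar m=1+\beta-\kappa\beta\ge\nu/4\ge\nu\alpha/8 .
\]
If $\beta\ge1$, then $(\kappa\beta)^2\le\beta^2+(3-\nu)\alpha\le4-\nu\alpha$. Hence
\[
3-\alpha-\kappa\bar m=\tfrac12(1+\beta)(2-\kappa\beta)\ge\nu\alpha/4 .
\]
This proves the first inequality. For the second, $3-\bar m$ equals $1+\alpha\le2\alpha$ when $\beta\le1$, and $(5\alpha-\alpha^2)/2$ when $\beta\ge1$.
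\end{proof}

\subsection{Proof of Lemma \ref{triangle}}

After rescaling the points and $\ell$, and multiplying $\varphi$ by a constant, we may assume that $L=1$ and $\varphi(1)=1$. The local exponent
\[
a(r)=\frac{r\varphi'(r)}{\varphi(r)}=\frac{2(\ell/r)^\delta}{1+(\ell/r)^\delta}
\]
lies in $(0,2)$ and satisfies $0\le-ra'\le\delta a$. Let $\alpha=a(1)$ and $\beta=2-\alpha$. We have to show that $\cT^0\ge\alpha/200$. For $r\le1$,
\begin{equation}\label{slow}
r^2\le\varphi(r)\le r^\alpha,\qquad0\le(a(r)-\alpha)\varphi(r)\le\delta\varphi(r)\log\frac1{\varphi(r)}\le\delta(1-\varphi(r)).
\end{equation}
With $r=|z|$, we compare the two odd vector fields
\[
\nabla k_0(z)=\frac{\varphi(r)}{r^2}\big(z^\perp+a(r)\theta(z)z\big)\qquad\text{and}\qquad V(z)=z^\perp+\alpha\theta(z)z .
\]

\emph{The contribution of $V$.} Let $A_l$ be the angle of the triangle at $z_l$, and let $r_l$ be the length of the opposite side. Order $v=z_{il}$ and $v'=z_{jl}$ so that $\det(v,v')=h$. Then
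\[
\big(V(v)-V(v')\big)\cdot K_0(v-v')=1-\alpha h\,\frac{\theta(v')-\theta(v)}{r_l^2}.
\]
If $z_l$ is the leftmost or the rightmost vertex, then $\theta(v')-\theta(v)=A_l$. For the remaining vertex, $v$ and $v'$ lie on opposite sides of the vertical axis, and $\theta(v')-\theta(v)=A_l-\pi$. Since $r_l\le1$ and $\sum_lA_l=\pi$, the sum over $l$ is at least
\[
3-\alpha h\Big(\sum_l\frac{A_l}{r_l^2}-\pi\Big)=3-\alpha h\big[B(b^{-2}-1)+C(c^{-2}-1)\big]\ge3-\alpha,
\]
by Lemma \ref{A1}.

\emph{The contribution of $\nabla k_0-V$.} Grouping the terms by sides, this contribution equals
\[
\sum_l(\nabla k_0-V)(z_{ij})\cdot\big(K_0(z_{il})-K_0(z_{jl})\big),\qquad\text{where}\quad|K_0(z_{il})-K_0(z_{jl})|=\frac{|z_{ij}|}{|z_{il}||z_{jl}|}.
\]
By \eqref{slow} and $|\theta|\le\pi/2$, for $|z|=r\le1$ we have
\[
r\,|\nabla k_0(z)-V(z)|\le\kappa\big(\varphi(r)-r^2\big)+\frac{\pi\delta}2\big(1-\varphi(r)\big).
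\]
In particular the longest side contributes nothing. Put
\[
m_*=\frac{\varphi(b)-b^2}c+\frac{\varphi(c)-c^2}b .
\]
By \eqref{slow} and Lemma \ref{A2},
\[
m_*\le\bar m(\beta),\qquad\frac{1-\varphi(b)}c+\frac{1-\varphi(c)}b=m(2)-m_*\le3-m_* .
\]
Adding the two contributions, we obtain
\[
\cT^0\ge3-\alpha-\kappa m_*-\frac{\pi\delta}2(3-m_*).
\]
The right side is decreasing in $m_*$, so we may replace $m_*$ by $\bar m(\beta)$. Lemma \ref{A3} then gives
\[
\cT^0\ge\Big(\frac1{110}-\frac{5\pi\delta}4\Big)\alpha\ge\frac\alpha{200},
\]
which completes the proof. \qed

\end{document}
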